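\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Kb}{\overline K}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title{When there are only finitely many relations between solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a primitive non-invertible rational map, in any dimension, has only finitely many periodic self-correspondences up to iteration, unless it comes from a monomial map or has a cover which is not uniruled. These correspondences account for all algebraic relations among generic solutions of the associated difference equation. The same holds, suitably stated, for nonautonomous equations. This extends finiteness theorems of Ritt, Medvedev--Scanlon and Pakovich from curves to all dimensions. For primitive polarized endomorphisms, the exceptions are exactly the maps coming from tori and abelian varieties. The proofs use the boundedness of Fano varieties.
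\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic zero with an automorphism $\sigma$. A \emph{$\sigma$-variety} $(X,f)$ consists of an irreducible $k$-variety $X$ of dimension $d\geq 1$ and a dominant rational map $f:X\dashrightarrow X^\sigma$. It encodes the difference equation $\sigma(x)=f(x)$. In the \emph{autonomous case}, $\sigma$ is the identity on $k$ and $f$ is a self-map. The \emph{degree} $\delta$ of $(X,f)$ is the topological degree of $f$. We write $f^m=f^{\sigma^{m-1}}\circ\cdots\circ f^\sigma\circ f$, so that $(X,f^m)$ is a $\sigma^m$-variety.

We call an irreducible subvariety $Y\subset X^n$ \emph{periodic} if it dominates each factor and, for some $m\geq1$, the map $(f^m)^{\times n}$ sends it dominantly to $Y^{\sigma^m}$. Such subvarieties are the algebraic relations among generic solutions of the equation and its iterates. A \emph{periodic correspondence} is a periodic $Z\subset X^2$ of dimension $d$. Its \emph{ratio} is $\deg(\pi_2|_Z)/\deg(\pi_1|_Z)$. For example, in the autonomous case the graph of a dominant map $g$ commuting with an iterate of $f$ is a periodic correspondence of ratio $\deg g$.

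Freitag \cite{Fre} showed that if distinct generic solutions are ever dependent, then some four of them are. Kamensky and Moosa \cite{KM} proved an autonomous version which discounts the graphs of iterates. These results locate the first relation. They leave open how many relations there are, and this is what one needs to know in order to describe the periodic subvarieties of all the powers $X^n$. We address that question for the building blocks of the theory.

A \emph{cover} of $(X,f)$, of level $m$, is a $\sigma^m$-variety of dimension $d$ with a dominant equivariant rational map to $(X,f^m)$. A \emph{quotient} is the target of a dominant equivariant rational map.

\begin{defn}
The $\sigma$-variety $(X,f)$ is \emph{primitive} if no cover has a quotient of dimension strictly between $0$ and $d$. It is \emph{exceptional} if
\begin{itemize}
\item some cover has as a quotient $\Gm^d$ with a monomial map $x_i\mapsto c_i\prod_jx_j^{a_{ij}}$, or
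\item some cover is not uniruled.
\end{itemize}
\end{defn}

In the language of \cite{KM}, primitive means that every iterate is strongly primitive. Primitivity is automatic for curves. By \cite{DN}, it holds for a self-map of a surface when no power of the first dynamical degree is an integer. On $\PP^1$, the exceptional self-maps of degree at least two are the power, Chebyshev and Latt\`es maps.

\begin{mainthm}\label{main}
Let $(X,f)$ be a primitive $\sigma$-variety of degree $\delta\geq2$ which is not exceptional.
\begin{enumerate}
\item The ratios of the periodic correspondences form a cyclic subgroup of $\Q_{>0}$ contained in $\delta^{\Q}$. The number of periodic correspondences of a given ratio is finite, and is bounded independently of the ratio. Their periods are bounded.
\item For every $n$, each periodic subvariety of $X^n$ is an irreducible component of a closed set defined by conditions $(x_i,x_j)\in Z_{ij}$, where the $Z_{ij}$ are periodic correspondences.
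\end{enumerate}
\end{mainthm}

The map $f$ need not be a morphism, and nothing is assumed about its critical orbits or its other dynamical degrees. In the autonomous case, the theorem reduces all periodic subvarieties of all powers to a finite list and the iterates of $f$. Recall that an endomorphism $f$ of a projective variety is \emph{polarized} if $f^*H\cong H^{\otimes p}$ for an ample line bundle $H$ and an integer $p\geq2$.

\begin{mainthm}\label{auton}
Let $f$ be a primitive dominant rational self-map of $X$ of degree at least two.
\begin{enumerate}
\item Suppose $f$ is not exceptional. Then there are periodic correspondences $Z_1,\dots,Z_s$ such that every periodic correspondence has the form $(\id\times f^n)(Z_i)$ or $(f^n\times\id)(Z_i)$. There are finitely many maps $g_i$ such that every dominant rational map $g$ commuting with an iterate of $f$ has the form $f^n\circ g_i$. Each such $g$ satisfies $g^b=f^a$ for some $b\geq1$ and $a\geq0$.
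\item Suppose $f$ is a polarized endomorphism of a normal projective variety. Then the conclusions of \textup{(1)} fail if and only if $(X,f)$ has a common cover with a monomial map or with a self-map of an abelian variety.
\end{enumerate}
\end{mainthm}

An arbitrary dynamical system is built, up to covers, from primitive ones by fibrations. The generic fibers are nonautonomous, so the generality of Theorem \ref{main} is useful even for self-maps. The next result illustrates this. It has no primitivity assumption, and it applies to all commuting endomorphisms of $\PP^d$ of degree at least two.

\begin{mainthm}\label{commute}
Let $f$ and $g$ be commuting polarized endomorphisms of a projective variety $X$ with no common iterate. Then some cover of $(X,f)$ has quotients $X_1\dashrightarrow X_0$, with $X_0$ possibly a point, whose geometric generic fiber is a primitive exceptional $\sigma$-variety of degree at least two.
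\end{mainthm}

\subsection{Outline of the paper}
Section \ref{two} discusses earlier work. Section \ref{three} sets up the difference fields and valuations we use. In Section \ref{four} we bound the covers of $(X,f)$, which turns periodic correspondences into elements of a group $\Gamma$ of field automorphisms. In Section \ref{five} we find sets of valuations, built from the divisors along which $f$ fails to be finite and \'etale, which $\Gamma$ must permute. In Section \ref{six} these sets yield rational functions invariant under subgroups of $\Gamma$, and primitivity forces those subgroups to be finite.

\subsection{The differential analogue}
For differential equations, the counterpart of Freitag's theorem is proved in \cite{FJM}. The counterpart of Theorem \ref{main} is the $\omega$-categoricity of trivial strongly minimal sets. Hrushovski proved this in order one, using Jouanolou's theorem on invariant hypersurfaces (see \cite{FM}). It fails in order three \cite{FS}. For non-invertible rational difference equations, our finiteness statement holds in every order.

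\section{Commuting maps and periodic subvarieties}\label{two}

Following Fatou and Julia, Ritt \cite{Ritt} proved that commuting non-exceptional rational functions of degree at least two share an iterate. Medvedev and Scanlon \cite{MS} classified the invariant subvarieties of products of one-variable polynomials, including the nonautonomous case. They used the trichotomy of Chatzidakis and Hrushovski \cite{CH} to reduce to plane curves. Part (2) of Theorem \ref{main} is a reduction of the same kind, and the main new content of the theorem is part (1). For rational functions, Pakovich proved that the centralizer of a non-exceptional map is finite up to iterates \cite{Pak1}, described the invariant curves \cite{Pak2}, and studied bounds on their periods \cite{Pak3}. Beaumont \cite{Bea} extended the first of these results to the maps commuting with some iterate.

Much less is known in higher dimension. Dinh and Sibony \cite{DS} described commuting endomorphisms of $\PP^d$ with multiplicatively independent degrees. Ji, Song and Xie \cite{JSX} extended their theorem to polarized endomorphisms. For independent degrees these results are more precise than Theorem \ref{commute}. For dependent degrees, Kaufmann \cite{Kau} gave a classification on $\PP^2$. Nie and Zhao \cite{NiZ} study commuting skew products. The result closest to Theorem \ref{auton} is due to Zhang \cite{Zha}. He determined the periodic correspondences and commuting maps for all $f$ in a dense open set of endomorphisms of $\PP^d$, whose members have simple ramification and are not postcritically finite. Our conclusion is less explicit, but it applies to every primitive non-invertible map outside the exceptional class.

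Several ideas in the proof come from elsewhere. Cantat and de Cornulier \cite{CC} studied birational groups through their action on a set in which the hypersurfaces of $X$ form an almost invariant subset. Lonjou and Urech \cite{LU} used this structure to constrain the centralizers of birational maps which are not pseudo-regularizable. Our set $A$ is a version for non-invertible maps which also records ramification. The passage from infinitely many invariant hypersurfaces to an invariant function follows the pattern of \cite{BRS,Can}. Lemma \ref{markov} rests on the stabilization of limit degrees, which is related to Willis's tidy subgroups \cite{CH2,Wil}. The long runs of linearly disjoint squares in Lemma \ref{osc} are inspired by the chains of \cite{Pak1}.

\section{Reviewing $\sigma$-varieties and their valuations}\label{three}

\subsection{Difference fields}
We take $X$ smooth and projective and put $K=k(X)$. The rule $u\mapsto u^\sigma\circ f$ extends $\sigma$ to an endomorphism of $K$ with $[K:\sigma K]=\delta$. Extend it further to an automorphism of an algebraic closure $\Kb$, and let
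\[
L=\bigcup_{n\geq0}\sigma^{-n}K
\]
be the inversive closure of $K$. A cover of level $m$ is a finite extension $K'$ of $K$ with an endomorphism $\tau$ extending $\sigma^m$. Its degree is $\delta^m$, and its quotients correspond to the $\tau$-stable subfields containing $k$. Products of fields denote composita.

Let $E$ be a field of finite transcendence degree over $k$, and let $\gamma$ be an automorphism of $E$ with $\gamma k=k$. Choose a subfield $E_0$, finitely generated over $k$, over which $E$ is algebraic. The \emph{modulus}
\[
\Delta(\gamma)=[E_0\cdot\gamma E_0:\gamma E_0]\,/\,[E_0\cdot\gamma E_0:E_0]
\]
does not depend on $E_0$ and is multiplicative in $\gamma$. On $L$ we have $\Delta(\sigma)=\delta$.

\begin{lem}\label{powers}
\begin{enumerate}
\item Let $\tau,\tau'$ be automorphisms of $\Kb$ which agree on a subfield $L_0=\tau L_0$. Let $L_1$ be a finite extension of $L_0$ with $\tau L_1\subset L_1$. Then the Galois closure of $L_1/L_0$ is stable under $\tau$ and $\tau'$, and $\tau^e=\tau'^e$ on it for some $e\geq1$.
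\item Every cover $(K',\tau)$ of level $m$ embeds in $\Kb$ over $K$ in such a way that $\tau$ extends to an automorphism of $\Kb$ agreeing with $\sigma^m$ on $L$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Comparing degrees gives $\tau L_1=L_1$. So the Galois closure is $\tau$-stable, and $\tau^{-1}\tau'$ acts on it through its finite Galois group $G$. Some $\tau^{e_0}$ centralizes $G$, and $\tau'^{e_0}\in\tau^{e_0}G$. Take $e=e_0|G|$.

(2) The direct limit of $K'$ under $\tau$ contains a copy of $L$ on which $\tau$ acts as $\sigma^m$. Identify its algebraic closure with $\Kb$ over $L$.
\end{proof}

Until the proof of Theorem \ref{main} is complete, we assume:
\begin{equation}\tag{H}
(X,f)\text{ is primitive and not exceptional, and }\delta\geq2.
\end{equation}
This passes to covers. In particular we may replace $\sigma$ by a power, or $K$ by a finitely generated $\sigma$-stable field between $K$ and $L$. Neither operation changes $L$.

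\begin{lem}\label{basic}
\begin{enumerate}
\item Every cover of $(X,f)$ is rationally connected.
\item If $u\in K^*$ and the $\sigma^nu$, $n\geq0$, generate a group of finite rank modulo $k^*$, then $u\in k$.
\item If $k\subsetneq E\subset L$ and $\sigma E=E$, then $[L:E]$ is finite.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The maximal rationally connected fibration is functorial for dominant rational maps \cite[IV.5.5]{Kol}, so its base is a quotient. The base has dimension less than $d$ because the cover is uniruled. Hence it is a point.

(2) Suppose $u\notin k$. Let $H$ be the group generated by $k^*$ and the $\sigma^nu$. Let $\Omega\subset\Omega_{K/k}$ be the $k$-span of the forms $dh/h$ for $h\in H$. It has finite dimension and $\sigma$ acts on it injectively, so $\sigma\Omega=\Omega$. By primitivity, $H$ contains algebraically independent elements $h_1,\dots,h_d$.

Let $E\subset K$ be generated over $k$ by the ratios of nonzero $d$-fold wedge products of elements of $\Omega$. Then $\sigma E=E$. If $K/E$ were finite we would get $\delta=1$, so $E=k$ by primitivity. By Cramer's rule, each $h\in H$ satisfies $dh/h=\sum c_i\,dh_i/h_i$ with $c_i\in k$. Taking the residue at a divisorial valuation which is nonzero on $h_i$ and zero on the other $h_j$ shows that $c_i\in\Q$. Thus $H/k^*$ has rank $d$. It is free, since it embeds in the group of divisors. A basis defines a monomial quotient $X\dashrightarrow\Gm^d$, contrary to (H).

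(3) The field $E\cap K$ is $\sigma$-stable and is not $k$, so $K$ is finite over it. Hence $EK/E$ is finite. The subfield $\sigma(EK)$ has the same degree over $E$, so it equals $EK$. Therefore $EK=L$.
\end{proof}

\subsection{Valuations}
In this subsection, all subfields of $\Kb$ contain $k$ and have transcendence degree $d$. For such a field $E$, let $V(E)$ be the set of nontrivial valuations $v:E^*\to\Q$ which are trivial on $k$ and whose residue field has transcendence degree $d-1$. \emph{Proportional valuations are not identified.} If $E$ is finitely generated, these are the positive multiples of divisorial valuations, and we give $V(E)$ the discrete topology. In general we use the inverse limit topology. Restriction maps are surjective and proper. Automorphisms preserving $k$ act on the right, by $v\gamma=v\circ\gamma$.

A set of valuations is \emph{$E$-saturated} if it is a union of fibers of restriction to $E$. Every compact open set is saturated for some finitely generated field. Let
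\[
A_0=\{\operatorname{ord}_D: D\subset X\text{ a prime divisor}\}\subset V(K),
\]
and let $A$ be the preimage of $A_0$ in $V(L)$. We use three standard facts.

\begin{itemize}
\item[(V1)] If $E_1$ and $E_2$ are linearly disjoint over $E$, then valuations on $E_1$ and $E_2$ which agree on $E$ have a common extension to $E_1E_2$. Consequently, restriction to any field $E$ is an open map. Indeed, given a finitely generated $E_1$, choose a finitely generated $E_0\subset E$ over which $E$ and $E_0E_1$ are linearly disjoint. Then $E_1$-saturated sets have $E_0$-saturated images in $V(E)$.
\item[(V2)] (Abhyankar's lemma.) If $E_1$ and $E_2$ are algebraic over a common subfield, then $v((E_1E_2)^*)=v(E_1^*)+v(E_2^*)$.
\item[(V3)] A generically finite dominant map is finite \'etale between dense open sets. So if $E\subset L$ is finitely generated, and $A_E\subset V(L)$ is defined like $A$ from a smooth projective model of $E$, then the symmetric difference of $A_E$ and $A$ is compact. In particular, $A\gamma$ and $A$ have compact symmetric difference for every automorphism $\gamma$ of $L$ preserving $k$.
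\end{itemize}

An \emph{eigenfunction} of an automorphism $\gamma$ is an element $u\in L^*$ with $\gamma u\in k^*u$. Ranks of groups of functions are always taken modulo $k^*$.

\begin{lem}\label{functions}
Let $K\subset E\subset L$ with $E$ finitely generated. Let $S_1,S_2,\dots$ be infinitely many disjoint, nonempty, compact, $E$-saturated subsets of $A$.
\begin{enumerate}
\item Let $C\subset V(L)$ be relatively compact. The $u\in E^*$ such that $v\mapsto v(u)$ agrees on $A\cup C$ with a finite linear combination of the indicator functions $\one_{S_j}$ form a group of infinite rank.
\item If an automorphism $\gamma$ of $L$ preserves $k$ and each $S_j$, then its eigenfunctions in $E$ form a group of infinite rank.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $E\subset\sigma^{-r}K$ for some $r$, a smooth projective model $X'$ of $E$ is rationally connected. So $\Pic(X')$ is finitely generated. Enlarge $C$ to a compact $E$-saturated set containing the symmetric difference of $A_E$ and $A$. Discard the finitely many $S_j$ meeting $C$. The others are the preimages of reduced divisors on $X'$ with no common components. The principal divisors among their combinations form a group of infinite rank. Requiring $v(u)=0$ for $v\in C$ imposes finitely many linear conditions.

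(2) Take $u$ as in (1), with $C=A\gamma\setminus A$. For $v\in A$ we get $v(\gamma u)=(v\gamma)(u)=v(u)$. So the coefficients of the minimal polynomial of $\gamma u/u$ over $K$ have no poles on $X$. They are constant, and $\gamma u/u\in k$.
\end{proof}

Let $\mathcal G$ be the directed graph with vertex set $V(K)$ and edges $w\to w\sigma$. Each vertex has one outgoing edge and between $1$ and $\delta$ incoming edges. The vertices $w\sigma^n$, $n\geq0$, are \emph{downstream} of $w$. Two vertices are in the same component exactly when some vertex is downstream of both. An edge is \emph{bad} if exactly one of its ends is in $A_0$. By (V3) there are finitely many bad edges. By a \emph{component of $A_0$} we mean a component of the subgraph induced on $A_0$.

\begin{lem}\label{fincomp}
The set $A_0$ has only finitely many finite components.
\end{lem}

\begin{proof}
Otherwise infinitely many of them touch no bad edge. These are components of $\mathcal G$, so their preimages in $V(L)$ are $\sigma$-invariant. Lemma \ref{functions}(2) gives a nonconstant eigenfunction of $\sigma$ in $K$, contradicting Lemma \ref{basic}(2).
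\end{proof}

\section{Finite groups and covers}\label{four}

The following is \cite[Theorems 1.8 and 4.2]{PS}, made unconditional by Birkar \cite{Bir}. The bound on generators holds because a subgroup of bounded index fixes a point on a smooth model, and so embeds in $\mathrm{GL}_d(k)$.

\begin{fact}\label{jordan}
There is a constant $J=J(d)$ such that every finite group of birational transformations of a rationally connected variety of dimension $d$ has a normal abelian subgroup of index at most $J$ which is generated by at most $d$ elements.
\end{fact}

\begin{prop}\label{tower}
Let $M\subset\Kb$ be a Galois extension of $K$ with $\sigma M\subset M$, unramified over a dense open set $U\subset X$. Then $M/K$ is finite.
\end{prop}

\begin{proof}
Let $M_n$ be the compositum of the Galois subextensions of $M/K$ of degree at most $n$. It is finite over $K$, because the \'etale fundamental group of $U$ is topologically finitely generated. If $K_1$ is one of these subextensions, then so is $K\cdot\sigma K_1$. Thus $\sigma M_n\subset M_n$. So $M_n$ is a cover, and it is rationally connected. By Fact \ref{jordan}, $M_n/M_J$ is abelian for $n\geq J$. Replacing $K$ by $M_J$, we may assume that $M/K$ is abelian.

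Let $\Sigma\subset V(K)$ be the set of valuations with finite ramification index in $M$. These are the valuations whose extensions to $M$ have cyclic value group, so $\Sigma\sigma\subset\Sigma$. The $u\in K^*$ with $w(u)=0$ for all $w\in\Sigma$ therefore form a $\sigma$-stable subgroup of $\mathcal O(U)^*$. It has finite rank, so it equals $k^*$ by Lemma \ref{basic}(2). Hence there are $w_1,\dots,w_s\in\Sigma$ such that a unit on $U$ killed by every $w_i$ is constant.

The inertia groups of the $w_i$ generate a finite subgroup of $\Gal(M/K)$. Let $M'$ be its fixed field. Choose a smooth projective model of $K$, dominating $X$, on which the $w_i$ are centered on divisors. Let $U'$ be the complement of the finitely many divisors of this model which ramify in $M'$. Then $\mathcal O(U')^*=k^*$, and $M'$ is unramified over $U'$ by purity. The Kummer sequence gives $H^1(U',\Z/n)\cong\Pic(U')[n]$. These groups have bounded order, since $\Pic(U')$ is finitely generated. So the abelian extension $M'/K$ is finite, and then so is $M/K$.
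\end{proof}

\begin{lem}\label{core}
Let $M$ be the compositum of the finite Galois extensions $K_1/K$ with $K\cdot\sigma K_1=K_1$. Then $\sigma M\subset M$, and:
\begin{enumerate}
\item Every divisor of $X$ which ramifies in $M$ lies in a finite component of $A_0$.
\item If $\tau\in\Aut(\Kb)$ agrees with $\sigma^m$ on $L$, where $m\geq1$, then every finite $\tau$-stable extension of $L$ lies in $ML$.
\item The extension $M/K$ is finite.
\end{enumerate}
Only \textup{(3)} uses \textup{(H)}.
\end{lem}

\begin{proof}
(1) If $w$ and $w\sigma$ both lie in $A_0$, then (V2), applied to $K_1=K\cdot\sigma K_1$, shows that they have the same ramification index in $K_1$. So this index is constant on components of $A_0$. Only finitely many divisors ramify in $K_1$, and the claim follows.

(2) By Lemma \ref{powers}(1), the extension lies in a finite Galois extension of $L$ stable under $\sigma^m$. The compositum of the $\sigma$-translates of the latter is a finite Galois extension $L(a)$ stable under $\sigma$. For large $n$, the field $(\sigma^{-n}K)(a)$ is Galois over $\sigma^{-n}K$ and equals $(\sigma^{-n}K)(\sigma a)$. Then $K_1=K(\sigma^na)$ satisfies $K\cdot\sigma K_1=K_1$, and $L(a)=LK_1$.

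(3) Combine (1), Lemma \ref{fincomp}, purity and Proposition \ref{tower}.
\end{proof}

Let $\Gamma(L)$ be the group of $k$-automorphisms of $L$ which commute with some positive power of $\sigma$. The field $ML$ is the inversive closure of the cover $M$, so $\Gamma(ML)$ is also defined. Let $x\in X(K)$ be the generic point.

\begin{prop}\label{group}
The periodic correspondences of $(X,f)$ are exactly the loci $Z_\gamma$ of $(x,\gamma x)$ over $k$, for $\gamma\in\Gamma(ML)$. The ratio of $Z_\gamma$ is $\Delta(\gamma)$.
\end{prop}

\begin{proof}
If $\gamma$ commutes with $\sigma^m$, then $\sigma^m(x,\gamma x)=(f^m(x),f^m(\gamma x))$. So $Z_\gamma$ is periodic, with period dividing $m$. Its ratio is $\Delta(\gamma)$ by definition.

Conversely, a periodic correspondence $Z$ is a cover $(k(Z),\tau)$ of some level $m$ in two ways. Embed it by Lemma \ref{powers}(2), using the first projection, and let $L'=\bigcup_n\tau^{-n}k(Z)$. The second projection gives a $k$-embedding $\gamma:L\to L'$ with $\tau\gamma=\gamma\sigma^m$, and $Z$ is the locus of $(x,\gamma x)$. The field $L'$ is finite over $L$ and over $\gamma L$, with degrees bounded by those of the projections.

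Extend $\gamma$ to an automorphism of $\Kb$. Both $\tau$ and $\gamma^{-1}\tau\gamma$ agree with $\sigma^m$ on $L$. By Lemma \ref{core}, $ML$ is the largest finite $\tau$-stable extension of $L$, and $\gamma(ML)$ is the largest finite $\tau$-stable extension of $\gamma L$. Each is therefore the largest such extension of $L'$, so $\gamma(ML)=ML$. By Lemma \ref{powers}(1), there is $e\geq1$ with $\tau^e=\sigma^{me}=\gamma^{-1}\tau^e\gamma$ on $ML$. So $\gamma$ restricts to an element of $\Gamma(ML)$.
\end{proof}

\section{Critical classes of valuations}\label{five}

Write $\Gamma=\Gamma(L)$. Let $\Gamma^+$ be the group of automorphisms of $L$ which preserve $k$ setwise and commute with a positive power of $\sigma$. It contains $\Gamma$ and $\sigma$. For $\gamma\in\Gamma^+$, choose $r$ such that $\gamma$ commutes with $\sigma^r$ and $\gamma^{\pm1}K\subset\sigma^{-r}K$. Then
\begin{equation}\label{sandwich}
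\sigma^rK\subset\gamma K\subset\sigma^{-r}K.
\end{equation}

A valuation $v\in V(L)$ is the same thing as a bi-infinite path in $\mathcal G$, namely $v_n=(v\sigma^n)|_K$. Two valuations are in the same \emph{class} if their paths agree for all large $n$. Classes are open and $K$-saturated, and $\sigma$-orbits of classes correspond to components of $\mathcal G$. A class is \emph{periodic} if its paths end in a cycle. It then contains exactly one $\sigma$-periodic valuation. The other classes are \emph{wandering}, and $\sigma$ permutes them freely.

Suppose $v$ is not periodic. No vertex $w$ has every $v_n$ downstream of it. Otherwise $w$ would reach $v_0$ along arbitrarily long paths, so its forward orbit would be finite, and a bi-infinite path in that orbit is periodic. Thus, given a finite set of vertices, there is $n$ such that every path through $v_n$ at time $n$ avoids this set at all earlier times. As there are finitely many bad edges, we may define
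\[
c^-(v)=\lim_{n\to-\infty}\one_{A_0}(v_n),\qquad c^+(v)=\lim_{n\to+\infty}\one_{A_0}(v_n).
\]
The first is defined for nonperiodic $v$, and is locally constant. The second is defined on wandering classes, and is constant on each. For a periodic valuation $P$, put $c^-(P)=1$ if its class contains a nonperiodic $v$ with $c^-(v)=1$, and $c^-(P)=0$ otherwise. The argument above also gives:
\begin{itemize}
\item[($*$)] If $S$ is a compact set of nonperiodic valuations, then for large $j$ the set $S\sigma^{-j}$ avoids any given compact set, and $\one_A=c^-$ on it.
\end{itemize}

By \eqref{sandwich}, $\Gamma^+$ permutes the classes. It preserves periodicity. It also preserves $c^-$ and $c^+$. Indeed, $v\gamma\sigma^{rn}=v\sigma^{rn}\gamma$, the points $v\sigma^{rn}$ leave every compact set in the relevant direction, and (V3) applies. For the same reason, classes and the functions $c^\pm$ are unchanged by the two replacements described after (H).

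\begin{defn}
A wandering class $T$ is \emph{critical} if
\[
B_T=\{v\in T:c^-(v)\neq c^+(v)\}
\]
is nonempty. It has \emph{type I} if $c^+=0$ on $T$, and \emph{type II} if $c^+=1$. A periodic class is \emph{critical}, of \emph{type III}, if $c^-$ takes both values on its nonperiodic elements.
\end{defn}

The component of a critical class contains a bad edge. So the critical classes fall into finitely many $\sigma$-orbits. They are permuted by $\Gamma^+$.

In each component which has a bad edge and no cycle, fix a vertex downstream of both ends of all its bad edges, and call it the \emph{gate}. A vertex downstream of a gate is \emph{late}. If $v_0$ is late, then $\one_A(v)=c^+(v)$. All but finitely many of the vertices downstream of bad edges are late.

Every path in $B_T$ crosses a bad edge. So it passes through the gate, at a time $n_T$ which depends only on $T$. Hence $B_T$ is compact and open. Put
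\[
B^+=\bigcup_{n_T\leq0}B_T,\qquad W=B^+\cup\{v:c^-(v)=1\}.
\]
Thus $B^+$ consists of the $v$ with $v_0$ late and $c^-(v)\neq c^+(v)$. Each $B_T\subset B^+$ lies over a single vertex. We have $W\sigma\subset W$. Both $B^+$ and $W$ are invariant under every element of $\Gamma^+$ which fixes all critical classes.

\begin{lem}\label{almost}
The sets $A\setminus W$ and $W\setminus(A\cup B^+)$ are relatively compact.
\end{lem}

\begin{proof}
A valuation $v$ in either set satisfies $v\notin B^+$ and $c^-(v)\neq\one_A(v)$. We show that there are finitely many possibilities for $v_0$. If $v$ is not periodic, then $v_0$ is downstream of a bad edge. It is not late, since $v\notin B^+$. If $v$ is periodic, then either its component contains a bad edge, or its component is just a cycle contained in $A_0$. There are finitely many such cycles by Lemma \ref{fincomp}.
\end{proof}

A \emph{shell} is a nonempty compact open set $S$ of nonperiodic valuations on which $c^-=1$ and whose $\sigma$-translates are disjoint. For instance, $B_T$ is a shell if $T$ has type I. A shell is $\sigma^{-r}K$-saturated for some $r$. So by ($*$), the sets $S\sigma^{-j}$ for large $j$ satisfy the hypotheses of Lemma \ref{functions} with $E=K$. Classes of types II and III need more work.

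\subsection{Classes of type II}

\begin{lem}\label{markov}
For $\gamma\in\Gamma^+$ there is a finitely generated field $E$, with $K\subset E\subset L$, such that the $E$-saturation of every $\gamma$-invariant compact open set $S\subset V(L)$ is $\gamma$-invariant.
\end{lem}

\begin{proof}
For $I\subset\Z$ put $K_I=\prod_{n\in I}\gamma^nK$. The degrees $[K_{[0,n+1]}:K_{[0,n]}]$ are nonincreasing, so they are constant for $n\geq r$, say. Put $E=K_{[0,r]}$. Comparing degrees shows that $E^-=K_{(-\infty,r]}$ and $E^+=K_{[0,\infty)}$ are linearly disjoint over $E$.

The image $\overline S$ of $S$ in $V(K_\Z)$ is compact and open, so it is $K_I$-saturated for a finite set $I$. It is $\gamma$-invariant, so we may translate $I$. Hence $\overline S$ is both $E^-$-saturated and $E^+$-saturated. Suppose $v\in\overline S$ and $v'$ agree on $E$. By (V1), some $v''$ agrees with $v$ on $E^-$ and with $v'$ on $E^+$. Then $v''\in\overline S$, and so $v'\in\overline S$. Thus the $E$-saturation of $S$ is the preimage of $\overline S$, which is $\gamma$-invariant.
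\end{proof}

\begin{lem}\label{etale}
Suppose there is no critical class of type I or III. If a subgroup $\Lambda\subset\Gamma^+$ fixes every critical class, then $K_\Lambda=\prod_{\lambda\in\Lambda}\lambda K$ is finitely generated.
\end{lem}

\begin{proof}
Every $v\in W$ is integer-valued on $K$. For $v\in B^+$ this holds because $B^+\subset A$. If $c^-(v)=1$, it holds because $v_0$ is downstream of a vertex of $A_0$. Since $W$ is $\Lambda$-invariant, (V2) and \eqref{sandwich} show that every $v\in W$ is integer-valued on $K_\Lambda$.

Let $A_1$ be the set of vertices of $A_0$ whose whole fiber lies in $W$. It is cofinite in $A_0$ by Lemma \ref{almost}. Put $A'=\bigcup_{n\geq0}A_1\sigma^n$. We claim that there is $N$ with $v\sigma^N\in W$ for all $v$ lying over $A'$.

The class $T$ of such a $v$ meets $W$. A noncritical class which meets $W$ is contained in $W$. So if $v\notin W$, then $T$ has type II, $v\in B_T$ and $n_T>0$. The vertices of $A'\setminus A_0$ in components of type II are downstream of bad edges and are not late, so they form a finite set. The sets $B_T$ with $n_T=n$ are the translates by $\sigma^{-n}$ of finitely many compact sets. By ($*$), those of type II do not meet the preimage of $A'$ once $n$ exceeds some $N$. This proves the claim.

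Let $M$ be the compositum of all finite extensions of $K$ on which every valuation lying over $A'$ is integer-valued. The field $K$ has this property, and by (V2) so does $M$. The extension $M/K$ is Galois. It is unramified along $A_1$, and hence over a dense open set. Since $A'\sigma\subset A'$, the field $K\cdot\sigma M$ has the property too, so $\sigma M\subset M$. By Proposition \ref{tower}, $M/K$ is finite. By the claim and (V2), $K\cdot\sigma^NK_\Lambda\subset M$.
\end{proof}

It follows that \emph{there is at least one critical class}. Otherwise the lemma would apply to $\Lambda=\langle\sigma\rangle$, and $L$ would be finitely generated, which is impossible as $\delta\geq2$.

\subsection{Classes of type III}
Let $T$ have type III. Let $P$ be its periodic valuation and put $T^*=T\setminus\{P\}$. In this subsection we assume $P\sigma=P$, as we may after replacing $\sigma$ by a power.

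Call a finitely generated field $E$ \emph{admissible} if $\sigma E\subset E$ and $\bigcup_n\sigma^{-n}E=L$. In that case $[E:\sigma E]=\delta$. For $v\in T^*$ put
\[
t_E(v)=\min\{n\in\Z: v=P\text{ on }\sigma^nE\}.
\]
Then $t_E(v\sigma)=t_E(v)-1$. Write $t=t_K$. For an integer $\ell\geq0$, say that $E$ has \emph{depth at most $\ell$} if $c^-(v)=c^-(v')$ whenever $v,v'\in T^*$ agree on $E$ and $t_E(v)>\ell$.

Fix $\ell$ larger than the distance to $P|_K$ from every end of a bad edge in its component. Then $K$ has depth at most $\ell$. If $\gamma\in\Gamma^+$ fixes $P$ and commutes with $\sigma$, then $t_{\gamma E}(v)=t_E(v\gamma)$, so $\gamma$ preserves depth. Put $\kappa=(2\ell+1)\delta$.

\begin{lem}\label{osc}
If $E$ and $E'$ are admissible of depth at most $\ell$, then any two values of $t_E-t_{E'}$ on $T^*$ differ by at most $\kappa$.
\end{lem}

\begin{proof}
Put $E_{i,j}=\sigma^iE\cdot\sigma^jE'$. The degree $[E_{i-1,j}:E_{i,j}]$ depends only on $i-j$; call it $e_{i-j}$. It lies between $1$ and $\delta$. Adjoining $\sigma^{j-1}E'$ shows that $e_{s+1}\leq e_s$. So the sequence $(e_s)$ drops at most $\delta-1$ times.

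Suppose two values of $t_E-t_{E'}$ differ by more than $\kappa$. Then there is an integer $s$ between them such that the sequence is constant on $[s-\ell,s+\ell+1]$. Hence
\[
[E_{s-\ell-1,-\ell-1}:E_{s,-\ell-1}]=e_s^{\ell+1}=[E_{s-\ell-1,0}:E_{s,0}].
\]
So $E_{s-\ell-1,0}$ and $E_{s,-\ell-1}$ are linearly disjoint over $E_{s,0}$.

Take any $v,v'\in T^*$ with $(t_E-t_{E'})(v)\geq s\geq(t_E-t_{E'})(v')$. Translating each by a power of $\sigma$, we arrange that $t_E(v)=s$ and $t_{E'}(v')=0$. Both then agree with $P$ on $E_{s,0}$. By (V1), some $v''$ agrees with $v$ on $\sigma^{s-\ell-1}E$ and with $v'$ on $\sigma^{-\ell-1}E'$. It lies in $T^*$, and the depth assumption gives $c^-(v)=c^-(v'')=c^-(v')$. Each element of $T^*$ can play the role of $v$ or of $v'$, and both roles occur. So $c^-$ is constant on $T^*$, a contradiction.
\end{proof}

\begin{lem}\label{shell}
Let $\Lambda\subset\Gamma^+$ be a subgroup which fixes $P$ and is normalized by $\sigma$. If $|t(v\lambda)-t(v)|\leq\kappa$ for all $v\in T^*$ and $\lambda\in\Lambda$, then $\Lambda$ preserves a shell.
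\end{lem}

\begin{proof}
Let $N$ be the set of valuations agreeing with $P$ on $K_\Lambda=\prod_\lambda\lambda K$. It is compact and $\Lambda$-invariant, and $N\sigma\subset N$. Moreover
\[
\{t\leq-\kappa\}\cup\{P\}\subset N\subset\{t\leq0\}\cup\{P\}.
\]
The set on the left is open, and restriction to $K_\Lambda$ is an open map. So $P|_{K_\Lambda}$ is an isolated point, and $N$ is open. Every $v\in T^*$ has exactly one $\sigma$-translate in $N\setminus N\sigma$. Hence $\{v\in N\setminus N\sigma:c^-(v)=1\}$ is a $\Lambda$-invariant shell.
\end{proof}

\begin{lem}\label{typeIII}
\begin{enumerate}
\item If $\gamma\in\Gamma$ fixes $P$ and commutes with $\sigma$, then $\sigma^a\gamma^b$ preserves a shell for some $a\in\Z$ and $b\geq1$.
\item If a subgroup $\Lambda\subset\Gamma$ fixes $P$ and is a union of finite subgroups normalized by $\sigma$, then $\Lambda$ preserves a shell.
\end{enumerate}
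\end{lem}

\begin{proof}
(1) Put $\varphi_n(v)=t(v\gamma^n)-t(v)$. By Lemma \ref{osc}, $\max\varphi_n-\min\varphi_n\leq\kappa$. The maxima are subadditive in $n$ and the minima are superadditive. So there is a real number $\alpha$ with $|\varphi_n-n\alpha|\leq\kappa$ for all $n\in\Z$. Thus
\begin{equation}\label{slope}
|t(v\sigma^a\gamma^b)-t(v)+(a-b\alpha)|\leq\kappa\qquad(a,b\in\Z).
\end{equation}
If $\alpha=a/b$ is rational, apply Lemma \ref{shell} to the group generated by $\sigma^a\gamma^b$.

Suppose $\alpha$ is irrational. For real $s$, let $K^{(s)}$ be the compositum of the fields $\sigma^a\gamma^bK$ with $a-b\alpha\geq s$. These fields decrease as $s$ increases. Since $K^{(0)}$ is a directed union of admissible fields and $K^{(1)}=\sigma K^{(0)}$, we have $[K^{(0)}:K^{(1)}]\leq\delta$. As $\Z+\Z\alpha$ is dense, it contains $s<s'$ in $[0,1]$ with $K^{(s)}=K^{(s')}$. Write $s'-s=a-b\alpha$. Then $\sigma^a\gamma^b$ maps $K^{(s)}$ onto itself, so $K^{(s)}=K^{(s-n(s'-s))}$ for all $n$. Hence $K^{(s)}=L$, and so $K^{(0)}=L$. But by \eqref{slope}, any $v\in T^*$ with $t(v)\leq-\kappa$ agrees with $P$ on $K^{(0)}$. This contradicts $v\neq P$.

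(2) Let $G\subset\Lambda$ be finite and normalized by $\sigma$. Then $K_G=\prod_{\lambda\in G}\lambda K$ is admissible, and $t_{K_G}(v)=\max_{\lambda\in G}t(v\lambda)$. So $K_G$ has depth at most $\ell$, and $t_{K_G}$ is $G$-invariant. Lemma \ref{osc} for $K$ and $K_G$ gives $|t(v\lambda)-t(v)|\leq\kappa$ for $\lambda\in G$. The bound does not depend on $G$, so Lemma \ref{shell} applies.
\end{proof}

\section{When there are finitely many relations}\label{six}

Let $F$ be the kernel of $\Delta:\Gamma\to\Q_{>0}$. We show first that $F$ is a torsion group, and then that it is finite.

\begin{lem}\label{eigen}
Let $\Lambda\subset\Gamma$ be a subgroup normalized by $\sigma$. If the common eigenfunctions of $\Lambda$ have infinite rank, then $\Lambda$ is finite.
\end{lem}

\begin{proof}
Take $d+1$ common eigenfunctions which are multiplicatively independent modulo $k^*$. They satisfy a polynomial relation over $k$. Eigenvectors with distinct characters are linearly independent, so two distinct monomials in them have the same character. Their ratio is a nonconstant element of the fixed field $L^\Lambda$. By Lemma \ref{basic}(3), $[L:L^\Lambda]$ is finite.
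\end{proof}

\begin{prop}\label{torsion}
We have $\Delta(\Gamma)\subset\delta^\Q$, and every element of $F$ has finite order.
\end{prop}

\begin{proof}
Let $\gamma\in\Gamma$. Replacing $\sigma$ by a power, we assume that $\sigma$ commutes with $\gamma$ and fixes each class of type III. Then $\gamma$ permutes the finitely many $\sigma$-orbits of critical classes. Choose a critical class $T$. We claim that some $\beta=\sigma^a\gamma^b$ with $b\geq1$ preserves each of a family of sets $S_j$ as in Lemma \ref{functions}.

If $T$ is wandering, choose $\beta$ fixing $T$. It preserves $B_T$ and all its $\sigma$-translates. In type I, $B_T$ is a shell, and the claim follows. In type II, take $E$ from Lemma \ref{markov} for $\beta$, and let $S_j$ be the $E$-saturation of $B_T\sigma^j$ for large $j$. These sets lie in $A$. They are disjoint because they lie in different classes. In type III, a power of $\gamma$ fixes $T$, and we use Lemma \ref{typeIII}(1).

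By Lemma \ref{functions}(2), the eigenfunctions of $\beta$ have infinite rank. The field they generate is mapped onto itself by $\sigma$. By Lemma \ref{basic}(3), some $d$ of them are algebraically independent. These generate a field which $\beta$ maps onto itself, so $1=\Delta(\beta)=\delta^a\Delta(\gamma)^b$. If $\gamma\in F$, this forces $a=0$. Then $\gamma^b$ has finite order by Lemma \ref{eigen}.
\end{proof}

\begin{prop}\label{locfin}
Let $\Lambda\subset F$ be a subgroup which fixes every critical class and is a union of finite subgroups normalized by $\sigma$. Then $\Lambda$ is finite.
\end{prop}

\begin{proof}
We first find $\Lambda$-invariant sets $S_j$ as in Lemma \ref{functions}, with $E=K$. Suppose there is a class of type I or III. After replacing $\sigma$ by a power, $\Lambda$ preserves a shell: use $B_T$ in type I and Lemma \ref{typeIII}(2) in type III. As $\sigma$ normalizes $\Lambda$, the translates of the shell are also invariant, and they give the $S_j$. Otherwise Lemma \ref{etale} lets us replace $K$ by $K_\Lambda$, so that $\Lambda$ acts on $V(K)$. There is then a class $T$ of type II. For large $j$, the invariant set $B_T\sigma^j$ lies over a single vertex of $A_0$. This vertex is fixed by $\Lambda$, and we let $S_j$ be its fiber.

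Define $B^+$ and $W$ for the present $K$ and $\sigma$. Take $u\in K^*$ as in Lemma \ref{functions}(1), with $C=W\setminus(A\cup B^+)$. The function $v\mapsto v(u)$ is a combination of the $\one_{S_j}$ on $W\setminus B^+$. It is constant on each $B_T\subset B^+$, since that set lies over one vertex. So it is $\Lambda$-invariant on $W$.

Let $\lambda\in\Lambda$ and $z=\lambda u/u$. Then $v(z)=0$ for all $v\in W$. Since $W\sigma\subset W$, the same holds for every $\sigma^nz$ with $n\geq0$. For large $n$ these functions lie in $K$, and by Lemma \ref{almost} their divisors are supported on one finite set of prime divisors. By Lemma \ref{basic}(2), $z\in k$. So the common eigenfunctions of $\Lambda$ have infinite rank, and Lemma \ref{eigen} applies.
\end{proof}

\begin{thm}\label{finite}
Under \textup{(H)}, the group $F$ is finite, and $\Delta(\Gamma)$ is a cyclic subgroup of $\delta^\Q$.
\end{thm}

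\begin{proof}
The group $\Q_{>0}\cap\delta^\Q$ is cyclic, so the second statement follows from Proposition \ref{torsion}.

Let $F_m$ be the centralizer of $\sigma^m$ in $F$. It is a torsion group normalized by $\sigma$. A subgroup of finite index fixes each class of type III and preserves each $\sigma^m$-orbit of wandering critical classes. On such an orbit it acts by translations, and hence trivially. This subgroup is the union of its finite cyclic subgroups, which commute with $\sigma^m$. By Proposition \ref{locfin} for $\sigma^m$, it is finite. So $F_m$ is finite.

It remains to bound $|F_m|$ independently of $m$. Let $r$ be the number of classes of type III plus the number of $\sigma$-orbits of wandering critical classes. The $F_m$-orbits of critical classes are finite and are permuted by $\sigma$. If one of them contains both $T$ and $T\sigma^a$ with $a\neq0$, then it is $\sigma^a$-invariant, so $T$ is periodic. Therefore each orbit has at most $r$ elements.

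Let $\Lambda_m$ be the subgroup of $F_m$ generated by the $r!$-th powers. It fixes every critical class and is normalized by $\sigma$. By Proposition \ref{locfin}, the increasing union $\Lambda=\bigcup_m\Lambda_{m!}$ is finite. On the other hand, $F_m$ acts faithfully on the cover $\prod_{\lambda\in F_m}\lambda K$, which is rationally connected. Fact \ref{jordan} gives $[F_m:\Lambda_m]\leq J\cdot(r!)^d$. Hence $F=\bigcup_mF_{m!}$ has at most $J\cdot(r!)^d\,|\Lambda|$ elements.
\end{proof}

\subsection{Translation back to periodic subvarieties}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Apply Theorem \ref{finite} to the cover $M$ of Lemma \ref{core}. By Proposition \ref{group}, the ratios form the group $\Delta(\Gamma(ML))$, and each ratio is attained at most $|F|$ times. The group $\Gamma(ML)$ is finitely generated, so one power of $\sigma$ commutes with all of it. This bounds the periods.
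\end{proof}

For part (2) we use a consequence of the Zilber dichotomy in $ACFA$ \cite{CH}, in the form given in \cite[Theorem 4]{KM}. For a primitive $\sigma$-variety, either every generic solution in a model of $ACFA$ has $SU$-rank one over $k$, or there is a quotient of the same dimension which is qf-internal to the fixed field. Such a quotient becomes birational to an identity map after base change, so it has degree one. Under (H) we therefore have, for every $m\geq1$:
\begin{itemize}
\item[(M)] Let $a$ be a solution of the equation of $(X,f^m)$ in a difference field extension of $(k,\sigma^m)$, and suppose $a$ is Zariski generic over $k$. Then $a$ has transcendence degree $0$ or $d$ over each inversive difference subfield containing $k$.
\end{itemize}

\begin{lem}\label{base}
If $k'$ is an algebraically closed inversive difference field extending $k$, then $(X_{k'},f)$ satisfies \textup{(H)}.
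\end{lem}

\begin{proof}
A quotient of a cover, of intermediate dimension, would contradict (M) over the algebraic closure of its function field. So $(X_{k'},f)$ is primitive.

Let $D\subset X_{k'}$ be a prime divisor not defined over $k$. Its generic point is generic in $X$ over $k$. Since $f$ is finite \'etale between dense open sets defined over $k$, the component of $\operatorname{ord}_D$ in the graph for $X_{k'}$ consists of divisors of the same kind. We claim that $\operatorname{ord}_D$ is downstream of infinitely many vertices. Otherwise it lies on a cycle, and this cycle is its whole component. Then $D$ is invariant under an iterate of $f$, so $d=1$ by (M). But then each vertex of the component has $\delta\geq2$ incoming edges, a contradiction. The claim applies equally to the cover $M$ of Lemma \ref{core}.

By the claim and Lemma \ref{core}(1), the extensions $K_1$ of that lemma, formed over $k'$, are branched only along divisors defined over $k$. In characteristic zero, \'etale fundamental groups are invariant under extension of algebraically closed fields. So these extensions descend to $k$, and they lie in $k'M$. Now let $(K',\tau)$ be a cover over $k'$. By Lemmas \ref{powers} and \ref{core}(2), we may assume that a power of $\tau$ is a power of $\sigma$ on $K'$, and that $\sigma^nK'\subset k'M$ for large $n$. So $K'$ is rationally connected, and in particular uniruled.

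If $K'$ had a monomial quotient, there would be $u\in k'M\setminus k'$ whose transforms under some $\sigma^m$ generate a group of finite rank modulo $k'^*$. Their divisors have finitely many components in all. By the claim, every component of the divisor of $u$ is defined over $k$. So $u\in k'^*M^*$, which contradicts Lemma \ref{basic}(2) for $(M,\sigma^m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Replacing $\sigma$ by a power, we may assume that the periodic subvariety $Y$ is invariant. Its generic point $(a_1,\dots,a_n)$ is then a tuple of generic solutions. Suppose, after renumbering, that $a_1,\dots,a_r$ is a minimal algebraically dependent subfamily. Let $k'$ be the algebraic closure of $k(a_3,\dots,a_r)$, which is inversive. By (M), the locus $Z$ of $(a_1,a_2)$ over $k'$ is a periodic correspondence of $X_{k'}$.

If $r\geq3$, then $Z$ is not defined over $k$. Let $k''$ be the algebraic closure of the free compositum over $k$ of infinitely many copies of the difference field $k'$. The copies of $Z$ are distinct periodic correspondences of $X_{k''}$ with the same ratio. This contradicts Lemma \ref{base} and part (1). So $r=2$, and we have shown:
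\begin{equation}\label{trivial}
\text{any pairwise non-interalgebraic $a_i$ are independent over $k$.}
\end{equation}
Hence $\dim Y=sd$, where $s$ is the number of interalgebraicity classes. For interalgebraic $a_i$ and $a_j$, let $Z_{ij}$ be the locus of $(a_i,a_j)$. An irreducible variety which contains $Y$ and satisfies the conditions $(x_i,x_j)\in Z_{ij}$ dominates each $Z_{ij}$. So it has dimension at most $sd$, and it equals $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{auton}]
(1) Here $\sigma$ belongs to $\Gamma(ML)$, and it generates a subgroup of finite index by Theorem \ref{finite}. Let $\gamma_1,\dots,\gamma_s$ be the elements with $1\leq\Delta(\gamma_i)<\delta$, and put $Z_i=Z_{\gamma_i}$. Every element has the form $\gamma_i\sigma^n$ or $\sigma^{-n}\gamma_i$ with $n\geq0$. The associated correspondences are $(\id\times f^n)(Z_i)$ and $(f^n\times\id)(Z_i)$.

If $g$ commutes with an iterate of $f$, then $g(x)=\gamma x$ for some $\gamma$ with $\Delta(\gamma)=\deg g\geq1$. So $\gamma^b=\sigma^a$ for some $b\geq1$ and $a\geq0$, and $g^b=f^a$. In each coset $\gamma\langle\sigma\rangle$ containing an element which defines a rational map, take such an element of least modulus, and call the map $g_i$. The other maps defined by that coset are the $f^n\circ g_i$.

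(2) Suppose the conclusions of (1) fail. Then $f$ is exceptional, and we need only consider a cover which is not uniruled. On the normalization of $X$ in its function field, the lifted map is a polarized endomorphism. A non-uniruled normal projective variety with a polarized endomorphism has a finite cover by an abelian variety to which the endomorphism lifts; see \cite{NZ} and \cite[Theorem 1.21]{GKP}. This gives the required common cover.

Conversely, a dominant monomial map, or a dominant self-map of an abelian variety, is an isogeny followed by a translation. Torsion points of order prime to the degree are periodic under the isogeny. Translations by these points give infinitely many periodic correspondences of ratio one. Each lifts to a periodic correspondence on a common cover, since an iterate maps the finite set of its lifts to itself. Pushing down to $X$ is finite-to-one, and neither step changes ratios. So $X$ has infinitely many periodic correspondences of ratio one. The conclusions of (1) allow only finitely many, because $\id\times f$ and $f\times\id$ multiply ratios by $\delta$ and $\delta^{-1}$.
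\end{proof}

\subsection{Commuting endomorphisms}
We now drop (H) and work in the autonomous case.

\begin{proof}[Proof of Theorem \ref{commute}]
Let $p$ and $q$ be the polarization factors of $f$ and $g$. Let $\sigma$ and $\theta$ be the endomorphisms they induce on $K$. These extend to commuting automorphisms of the direct limit $\widehat K$ of $K$ under $\sigma\theta$. We view $\Kb$ as the algebraic closure of $\widehat K$, and extend $\sigma$ to it.

We begin with an observation. Let $E\supset k$ be an algebraically closed subfield of $\Kb$, of transcendence degree $e$. Suppose $E$ is stable under an automorphism $\tau$ extending $\sigma^m|_K$. Let $k(y)$ be the field of definition of the locus $D$ of $x$ over $E$. Counting dimensions shows that $E$ is algebraic over $k(y)$. Since $D^\tau=f^m(D)$, the field $k(y)$ is $\tau$-stable. So it is a quotient of the cover $k(x,y)$. The dynamical degrees of this cover are the $p^{mi}$. By the product formula of \cite{DN}, the degrees of the quotient and of its generic fiber are at most $p^{me}$ and $p^{m(d-e)}$, and their product is $p^{md}$. Hence
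\begin{equation}\label{deg}
\Delta(\tau|_E)=p^{me}.
\end{equation}
The same holds with $\theta$ and $q$ in place of $\sigma$ and $p$.

If $p$ and $q$ are multiplicatively dependent, pass to iterates with $p=q$ and put $h=\theta\sigma^{-1}$. Otherwise put $h=\theta$. The $h$-periodic elements of $\widehat K$ form a relatively algebraically closed subfield, which $\sigma$ and $\theta$ map onto itself. It is proper, because no power of $h$ is the identity. Let $k'$ be its algebraic closure. In the independent case $k'=k$, by \eqref{deg} for $\theta$. Each $h$-periodic element is moved into $K$ by a power of $\sigma\theta$, and $k'\cap K$ is finitely generated. So one power $h^N$ fixes all of them. Extend $h^N$ to an automorphism $\eta$ of $\Kb$ over $k'$.

Choose $E\supsetneq k'$ minimal among the algebraically closed subfields of $\Kb$ stable under some $\sigma^m$. Let $y$ and $y'$ be the tuples attached above to $E$ and $k'$. Let $X_1\dashrightarrow X_0$ have function fields $k(y,y')\supset k(y,y')\cap k'$. These are quotients of the cover $k(x,y,y')$. The geometric generic fiber is a $\sigma^m$-variety $X'$ over $k'$, with function field $k'(y)$. It is primitive, by Lemma \ref{powers} and the minimality of $E$. Its degree is $p^{m\dim X'}\geq2$, by \eqref{deg}. Suppose that $X'$ is not exceptional.

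For each $j$, the automorphism $\eta^j\sigma^m\eta^{-j}$ agrees with $\sigma^m$ on $k'\widehat K$. With respect to it, $\eta^jy$ is a generic solution of the equation of $X'$. By Lemma \ref{powers}(1), any finite tuple of the points $\eta^jy$ therefore has periodic locus over $k'$. By \eqref{trivial}, the distinct fields $\eta^jE$ are independent over $k'$, so there are at most $d$ of them. Replacing $\eta$ by a power, we may assume that $\eta E=E$ and $m\mid N$. Then the locus of $(y,\eta^jy)$ is a periodic correspondence of $X'$, of ratio $\Delta(\eta|_E)^j$.

In the independent case, $\Delta(\eta|_E)=q^{N\dim X'}$ is not a rational power of $p$. This contradicts Theorem \ref{main}(1). In the dependent case, \eqref{deg} applied to $\sigma^N$ and to $\eta\sigma^N$ gives $\Delta(\eta|_E)=1$. By Theorem \ref{main}(1), the pairs $(y,\eta^jy)$ have only finitely many loci, so $y$ has a finite $\eta$-orbit. The minimal polynomials over $\widehat K$ of the coordinates of $y$ then have $h$-periodic coefficients. So $y$ lies in $k'$, contradicting $E\neq k'$.
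\end{proof}

\subsection{Further work}
Our methods leave three questions open. The first is the case $\delta=1$, where there may be no critical class. The second concerns rational maps with a non-uniruled cover which are not polarized. We do not know whether Theorem \ref{main} can fail for such a map when it does not come from an abelian variety. The third is whether the bound in Theorem \ref{main}(1) can be taken to depend only on the dimension and the algebraic degree of $f$.

\end{document}
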